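# A proof of Mann's conjecture on the probabilistic zeta function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if $G$ is a positively finitely generated profinite group, then $\sum_H\mu(H,G)|G:H|^{-s}$ converges absolutely in a right half-plane, as conjectured by Mann. The abscissa of absolute convergence exceeds that of the maximal subgroup zeta function by at most an absolute constant. The main step is a polynomial bound for the Möbius function of every finite almost simple group.

## 1. Introduction

Let $G$ be a finite or profinite group. In the profinite case, all subgroups considered are open. The Möbius function is defined by $\mu(G,G)=1$ and $\sum_{K\ge H}\mu(K,G)=0$ for $H<G$. For finite $G$, Hall [11] showed that $k$ random elements generate $G$ with probability $P_G(k)$, where
$$P_G(s)=\sum_{H\le G}\frac{\mu(H,G)}{|G:H|^{s}}.$$

A profinite group is *positively finitely generated* (PFG) if, for some $k$, it is generated with positive probability by $k$ Haar-random elements. Mann [24] conjectured that the generation probabilities of a PFG group are interpolated by a natural analytic function. In its precise form [25], the conjecture says that $P_G(s)$ converges absolutely in some right half-plane. Equivalently, $|\mu(H,G)|$ is polynomially bounded in $|G:H|$, and the number of subgroups of index $n$ with $\mu(H,G)\ne0$ is polynomially bounded in $n$.

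### Previous results

Mann [25] treated arithmetic groups with the congruence subgroup property. Lucchini proved the conjecture for prosoluble groups [20] and for groups whose nonabelian crowns have bounded rank [22]. The latter class includes adelic groups and groups of polynomial subgroup growth.

Lucchini [21] also reduced the conjecture to a uniform conjecture for finite almost simple groups, which Colombo and Lucchini [3] proved for alternating and symmetric groups. The groups of Lie type remained open. The Möbius function has been computed for some families of small rank [2, 6, 26, 29], and partial results for linear groups of arbitrary dimension appear in [4, 5].

### New results

Let $\sigma_\mu(G)$ be the infimum of the $s\ge0$ for which $\sum_H|\mu(H,G)||G:H|^{-s}$ converges. Define $\sigma_{\max}(G)$ in the same way from $\sum_M|G:M|^{-s}$, where $M$ runs over the maximal subgroups. In each theorem, $c$ is an absolute constant.

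**Theorem A.** *Every profinite group satisfies $\sigma_{\max}(G)\le\sigma_\mu(G)\le\sigma_{\max}(G)+c$. If $G$ is PFG, then $P_G(s)$ converges absolutely in a right half-plane. At each positive integer $k$ in that half-plane, it equals the probability that $k$ random elements generate $G$.*

**Theorem B.** *For every finite group $G$ and every real $s\ge0$,*
$$\sum_{H\le G}\frac{|\mu(H,G)|}{|G:H|^{s+c}}\ \le\prod_{M\ \mathrm{maximal}}\bigl(1+|G:M|^{-s}\bigr).$$

**Theorem C** (Lucchini's conjecture). *If $G$ is finite and almost simple, then $\sum_{|G:H|=n}|\mu(H,G)|\le n^c$ for all $n$.*

**Theorem D.** *If $G\le\Gamma\mathrm L_d(q)$ is irreducible, then $\sum_{H\le G}|\mu(H,G)|\le q^{cd^2}$.*

The proofs use the classification of finite simple groups.

### Method

Lucchini, Marion and Tracey [23] bound the number of generators of a maximal subgroup of an almost simple group by bounding the number of non-Frattini chief factors in each of its crowns. We apply this idea to every term of a chain of irreducible subgroups. The crown multiplicities control the number of ways to continue the chain, and hence the Möbius function on irreducible subgroups (§§3–4).

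Reducible subgroups are too numerous for this argument. We handle them by an exact factorisation of the Möbius function (§5). The separation of irreducible from reducible subgroups parallels the separation of transitive from intransitive subgroups in [3]. Cancelling non-semisimple modules by an alternating sum over flags is a device familiar from Hall algebras, as in [28]. Section 7 is a quantitative form of Lucchini's reduction [21, 22], with a complete proof.

## 2. Conventions and quoted results

All implied constants are absolute. Groups are finite until the proof of Theorem A. We write $q=p^f$ with $p$ prime, and $[\mathcal P]$ is $1$ or $0$ according as the statement $\mathcal P$ holds or not.

We use two facts due to Hall [11]. In a finite poset, $\mu(x,y)$ is the sum of $(-1)^l$ over the chains $x=x_0<\dots<x_l=y$. In a finite lattice, $\mu(x,\hat1)=0$ unless $x$ is a meet of coatoms, and dually.

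For $K\le G$, define a function on the subgroups of $G$ by $e_K(H)=[H\le K]$. These functions are linearly independent, and
$$e_Ke_L=e_{K\cap L},\qquad \sum_K\mu(K,G)\,e_K(H)=[H=G].\tag{1}$$

We also use the following count:

$$\text{there are at most }3n^2\text{ sequences of integers }\ge2\text{ with product at most }n.\tag{2}$$

Indeed, their number is at most $n^2\sum_{l\ge0}(\zeta(2)-1)^l$.

For $d\ge13$, a *classical subgroup* of $\mathrm{GL}_d(q)$ *over* a subfield $\mathbb F_{q_0}$ is a conjugate of one of
$$\mathrm{SL}_d(q_0),\quad \mathrm{SU}_d(q_0^{1/2}),\quad \mathrm{Sp}_d(q_0),\quad \Omega^\epsilon_d(q_0),$$
where in the last case $q_0$ is odd if $d$ is odd. Such a group $\Omega$ is quasisimple and absolutely irreducible, and its traces generate $\mathbb F_{q_0}$. Its normaliser consists of the scalar multiples of its similarities. Thus the normaliser is soluble modulo $\Omega$, and modulo scalars it contains $\Omega$ with index at most $\max(8,q_0)\le q_0^3$. See [13, Chapter 2].

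We quote the following results.

* **(R1)** There is an absolute constant $b$ such that every finite group has at most $n^b$ core-free maximal subgroups of index $n$ [17, Theorem 1.4 and the remark following it].
* **(R2)** A completely reducible subgroup of $\mathrm{GL}_d(q)$ can be generated by at most $3d/2$ elements [14]. It has at most $3d/2$ composition factors of order $p$ [9].
* **(R3)** A primitive group of degree $m$ not containing $\mathrm{Alt}(m)$ has order less than $4^m$ [27].
* **(R4)** Let $G$ be an almost simple group of projective similarities with classical socle and natural module $\mathbb F_{q_0}^d$, where $d\ge13$. A maximal subgroup not containing the socle lies in one of Aschbacher's classes $\mathcal C_1,\dots,\mathcal C_8$, or embeds in $\mathrm{Sym}(d+2)$, or has order less than $q_0^{3d}$ [1, 16]. The classes are described in [13, Chapter 4].
* **(R5)** Theorem C holds for $\mathrm{Alt}(m)$ and $\mathrm{Sym}(m)$, with a constant independent of $m$ [3].
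* **(R6)** For a PFG group, the number of maximal subgroups of index $n$ is polynomially bounded in $n$ [19].

We also use standard facts about a nonabelian simple group $S$. It is 2-generated, its order is divisible by $6$ or $10$, and every subgroup of $\mathrm{Out}(S)$ is generated by $O(1)$ elements.

## 3. Crowns and chains

A chief factor $Y/Z$ of $X$ is *Frattini* if $Y/Z\le\Phi(X/Z)$. Let $\tau(X)$ be the least $t\ge1$ such that a chief series of $X$ has

* at most $t$ nonabelian factors, and
* for each prime $r$, at most $t$ non-Frattini factors that are $r$-groups.

These numbers do not depend on the series.

**Lemma 3.1.**

1. *Let $P$ be a Sylow $r$-subgroup of $X$, generated by $t$ elements. A chief series of $X$ has at most $t$ non-Frattini factors of order divisible by $r$.*
2. *If $Y\trianglelefteq X$ is trivial or quasisimple, and every subgroup of $X/Y$ is $t$-generated, then $\tau(X)\le t+1$.*

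*Proof.* Let $N$ be a non-Frattini minimal normal subgroup of order divisible by $r$. We claim $N\cap P\not\le\Phi(P)$. If $N$ is abelian, it is complemented in $X$, hence in $P$. If $N$ is nonabelian, the claim follows from Tate's theorem [12, IV.4.7], which says that $N\cap P\le\Phi(P)$ forces $N$ to be $r$-nilpotent. So $PN/N$ needs fewer generators than $P$, and part 1 follows by induction.

Part 2 follows from part 1 applied to $X/Y$, since $Z(Y)\le\Phi(Y)\le\Phi(X)$. ∎

Let $\nu(X)$ be the product of the orders of the nonabelian composition factors of $X$. It is multiplicative in extensions. Intersecting with a composition series shows that $\nu(Y)\le\nu(X)$ for $Y\le X$. Define the *weight* of a step $X\ge Y$ by
$$w(X,Y)=\begin{cases}|X:Y|&\text{if }\nu(Y)=\nu(X),\\ 2&\text{otherwise.}\end{cases}$$
The weight of a chain $\mathbf X=(X_0\ge\dots\ge X_l)$ is the product of the weights of its steps. It is at most $|X_0:X_l|$.

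If $N\trianglelefteq X_0$, then
$$w(\mathbf X)\le w(\mathbf X\cap N)\,w(\mathbf XN/N).\tag{3}$$
Indeed, if a step preserves $\nu$, then so do both induced steps, and their indices multiply to its index. Otherwise one of the induced steps has weight $2$.

**Lemma 3.2.** *A group $X$ has at most $m^bw^{2\tau(X)}$ maximal subgroups $M$ with $|X:M|=m$ and $w(X,M)=w$.*

*Proof.* Put $t=\tau(X)$. By (R1), it suffices to show that there are at most $w^{2t}$ possible cores $C$. (Counting by cores goes back to [18].) Let $A$ be the socle of $X/C$.

Suppose that $A$ is abelian. Then $X/C=A\rtimes(M/C)$, so $w=m=|A|$. Let $\delta(A)$ be the number of non-Frattini factors $X$-isomorphic to $A$ in a chief series. Let $R(A)$ be the intersection of the cores of all maximal subgroups giving a socle $X$-isomorphic to $A$. The crown $C_X(A)/R(A)$ is isomorphic to $A^{\delta(A)}$ as an $X$-module ([8]; see also [23, §2]), and $C/R(A)$ is a maximal submodule.

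Given $A$, there are therefore at most $|\mathrm{End}_X(A)|^{\delta(A)}\le m^{\delta(A)}$ choices for $C$. Summing over the isomorphism types of order $m$, we have $\sum_A\delta(A)\le t$. Hence there are at most $\sum_Am^{\delta(A)}\le w^t$ such cores.

Suppose that $A$ is nonabelian. A primitive group has at most two minimal normal subgroups, so $C$ is the intersection of the centralisers of at most two nonabelian chief factors. This gives at most $t^2$ cores.

Since $w\ge2$, we have $w^t+t^2\le w^{2t}$. ∎

**Proposition 3.3.** *Let $\mathcal K$ be a family of subgroups of $G$ that is closed under taking overgroups. Suppose that each $K\in\mathcal K$ has $|G:K|\le n$ and $\tau(K)\le t$, and that each chain in $\mathcal K$ has weight at most $W$. Then*
$$\sum_{K\in\mathcal K}|\mu(K,G)|\le3n^{b+4}W^{2t}.$$
*One may always take $W=n$.*

*Proof.* The sum is at most the number of strict chains in $\mathcal K$ that start at $G$. Each refines to a chain $G=X_0>\dots>X_l$ in $\mathcal K$ with $X_i$ maximal in $X_{i-1}$. Such a chain has at most $2^l\le n$ subchains starting at $G$.

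By (2), there are at most $3n^2$ sequences of indices $m_i=|X_{i-1}:X_i|$. For each, there are at most $2^l\le n$ sequences of weights $w_i\in\{2,m_i\}$. By Lemma 3.2, at most $\prod_i m_i^bw_i^{2t}\le n^bW^{2t}$ chains have given indices and weights. ∎

## 4. Weights of chains of linear groups

**Lemma 4.1.** *Every chain of subgroups of $\mathrm{Sym}(m)$ has weight at most $16^m$.*

*Proof.* Put $g(1)=0$ and $g(m)=2m-3$ for $m\ge2$. We prove the bound $4^{g(m)}$ by induction. For $m\le4$ we have $m!\le4^{g(m)}$, so let $m\ge5$.

The steps starting at a group containing $\mathrm{Alt}(m)$ have total weight at most $4$. Let $X$ be the first term, if any, not containing $\mathrm{Alt}(m)$. It suffices to bound the weight of the chain from $X$ onwards by $4^{2m-5}$.

* If $X$ is intransitive, use (3), induction and $g(m_1)+g(m-m_1)\le2m-5$.
* If $X$ is imprimitive with $t$ blocks, use (3), induction and $t\,g(m/t)+g(t)=2m-t-3$.
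* If $X$ is primitive, use (R3). ∎

**Lemma 4.2.** *There is an absolute constant $c_0\ge13$ such that every completely reducible $X\le\mathrm{GL}(V)=\mathrm{GL}_d(q)$ satisfies one of the following.*

* (a) *$X$ permutes the summands of a decomposition $V=V_1\oplus\dots\oplus V_t$ into $t\ge2$ nonzero subspaces.*
* (b) *$X$ normalises a field extension of $\mathbb F_q$ of degree $t\ge2$ in $\mathrm{End}(V)$.*
* (c) *$X\le\mathrm{GL}(V_1)\otimes\mathrm{GL}(V_2)$, where $V=V_1\otimes V_2$ and $\dim V_1\ge\dim V_2\ge2$.*
* (d) *$|X|\le q^{c_0d}$, or $X$ modulo scalars embeds in $\mathrm{Sym}(d+2)$.*
* (e) *$d\ge13$ and $X$ has a normal classical subgroup.*

*Proof.* If $d\le12$, then (d) holds. Otherwise choose a classical subgroup $\Omega$ of least order normalised by $X$. One exists, since $X$ normalises $\mathrm{SL}_d(q)$. Use bars for images modulo scalars. If $\overline\Omega\le\overline X$, then $\Omega\le X$ because $\Omega$ is perfect, and (e) holds.

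Otherwise apply (R4) to a maximal subgroup of $\overline X\,\overline\Omega$ containing $\overline X$.

* Members of $\mathcal C_5$ and $\mathcal C_8$ normalise a smaller classical subgroup, so they do not occur.
* Classes $\mathcal C_1$ and $\mathcal C_2$ give (a), and $\mathcal C_4$ gives (c).
* In class $\mathcal C_3$, the group $X$ normalises a proper extension field $K$ of $\mathbb F_{q_0}$. If $K\otimes_{\mathbb F_{q_0}}\mathbb F_q$ is a field, we get (b). Otherwise $X$ permutes its primitive idempotents, and we get (a).
* In class $\mathcal C_6$, we have $|\overline X|\le d^2|\mathrm{Sp}_{2m}(r)|$ with $d=r^m$. In class $\mathcal C_7$, we have $|\overline X|\le q^{tm^2}t!$ with $d=m^t$ and $m,t\ge2$. Both bounds are $q^{O(d)}$, which gives (d).

The remaining alternatives in (R4) also give (d). ∎

**Proposition 4.3.** *Put $c_1=c_0+41$. Every chain of completely reducible subgroups of $\mathrm{GL}_d(q)$ has weight at most $q^{c_1(2d-1)}$.*

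*Proof.* We use induction on $d$, for all $q$ simultaneously. Let $X_0,\dots,X_{j-1}$ be the longest initial segment of the chain, possibly empty, whose terms satisfy (e).

*The steps starting at these terms have total weight at most $q^{41}$.* For $i<j$, the normal classical subgroup $\Omega_i$ is the last term of the derived series of $X_i$. So the $\Omega_i$ form a descending chain, and their trace fields are nested. Distinct $\Omega_i$ have distinct orders, so at most five occur over any one field $\mathbb F_{q_0}$.

A subgroup $Y\le X_i$ with $\nu(Y)=\nu(X_i)$ contains $\Omega_i$, because $X_i/\Omega_i$ is soluble and $\Omega_i$ is quasisimple. Work modulo scalars, and consider the steps starting at terms with a fixed $\Omega_i=\Omega$. Those ending in a group containing $\Omega$ have total weight at most $q_0^3$. There is at most one other, and it has weight $2$. Thus each field contributes at most $q_0^{20}$.

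The orders of a strictly descending chain of subfields of $\mathbb F_q$ have product at most $q^2$. The scalars contribute at most $q$. By (3), the claim follows.

It remains to bound the weight $w$ of the chain from $X=X_j$ onwards, if this term exists. Let $Y$ denote any term of this part of the chain. By Clifford's theorem, subnormal subgroups of $Y$ are completely reducible.

*Case (a).* Let $N_0$ be the kernel of the action of $X$ on the summands. Let $N_i$ be the subgroup of $N_0$ acting trivially on $V_1,\dots,V_i$. Then $N_{i-1}/N_i$ embeds in $\mathrm{GL}(V_i)$, and $Y\cap N_{i-1}$ is completely reducible on $V_i$. By (3), Lemma 4.1 and induction,
$$w\le16^t\prod_iq^{c_1(2\dim V_i-1)}\le q^{4t+c_1(2d-t)}.$$
This suffices, since $41+4t\le c_1(t-1)$.

*Case (b).* The group $Y\cap\mathrm{GL}_{d/t}(q^t)$ is completely reducible over $\mathbb F_q$. It is also completely reducible over $\mathbb F_{q^t}$, since $V$ is a quotient of the semisimple module $V\otimes_{\mathbb F_q}\mathbb F_{q^t}$. Thus $w\le t\,(q^t)^{c_1(2d/t-1)}=t\,q^{c_1(2d-t)}$, which suffices as before.

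*Case (c).* The group $Y\cap(\mathrm{GL}(V_1)\otimes1)$ is completely reducible on $V$, hence on $V_1$. The corresponding quotient of $X$ embeds in $\mathrm{PGL}(V_2)$, which has order at most $q^d$. Since $\dim V_1\le d/2$, we get $w\le q^{d+c_1(d-1)}$. This suffices, since $41+d\le c_1d$.

*Case (d).* Here $w\le\max(q^{c_0d},\,q\cdot16^{d+2})=q^{c_0d}$, which suffices. ∎

## 5. Irreducible semilinear groups

To accommodate graph automorphisms, we work in a slightly larger group than $\Gamma\mathrm L_d(q)$. Let $u\in\{1,2\}$, let $F$ be the ring $\mathbb F_q^{\,u}$, and put
$$V=F^d=V_1\oplus\dots\oplus V_u,\qquad \Gamma=\Gamma\mathrm L_d(q)\wr\mathrm{Sym}(u),\qquad\Gamma_0=\mathrm{GL}_d(q)^u.$$
A *submodule* means an $F$-submodule of $V$, that is, a direct sum of $\mathbb F_q$-subspaces of the $V_i$. A subgroup of $\Gamma$ is *irreducible* if its only invariant submodules are $0$ and $V$.

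If $X$ is irreducible, the sum of the minimal $(X\cap\Gamma_0)$-invariant submodules is $X$-invariant, so it equals $V$. Hence $X\cap\Gamma_0$ is a completely reducible subgroup of $\mathrm{GL}_{ud}(q)$. The group $\Gamma/\Gamma_0$ has order at most $2f^2\le q^3$, and its subgroups are 3-generated.

**Proposition 5.1.** *If $G\le\Gamma$ is irreducible, then $\sum_K|\mu(K,G)|\le q^{O(d^2)}$, where $K$ runs over the irreducible subgroups of $G$.*

*Proof.* Let $X\le G$ be irreducible. We first show that $\tau(X)\le12d$.

For $r\ne p$, Maschke's theorem and (R2) show that a Sylow $r$-subgroup of $X$ is generated by $3d+3\le6d$ elements. By Lemma 3.1, at most $6d$ non-Frattini chief factors have order divisible by $r$. Taking $r=2$ if $p$ is odd, and $r=3,5$ if $p=2$, we find at most $12d$ nonabelian chief factors.

For $r=p$, take a chief series through $X\cap\Gamma_0$. At most $3d$ factors below this term are $p$-groups, by (R2). At most $3$ non-Frattini factors above it are $p$-groups, by Lemma 3.1. Thus $\tau(X)\le12d$.

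By (3) and Proposition 4.3, every chain of irreducible subgroups has weight $q^{O(d)}$. Now apply Proposition 3.3 with $n=|G|\le q^{2d^2+3}$. ∎

All subrings below contain the identity.

**Lemma 5.2.** *There are at most $q^{O(d^2)}$ strict chains of semisimple subrings of $\mathrm M_d(\mathbb F_q)$.*

*Proof.* Let $R=\prod_iR_i$ be a semisimple subring, with $R_i=\mathrm M_{m_i}(K_i)$. It has at most $d$ factors. Let $Y$ be maximal among the proper semisimple subrings of $R$, with additive index $n$. We claim that $Y$ arises by one of these operations:

1. identifying two factors by a ring isomorphism;
2. replacing a factor $\mathrm M_m(K)$ by the centraliser $\mathrm M_a(K)\times\mathrm M_{m-a}(K)$ of an idempotent;
3. replacing a factor $\mathrm M_m(K)$ by the centraliser of a proper extension field of $K$;
4. replacing a factor $\mathrm M_m(K)$ by a conjugate of $\mathrm M_m(K_0)$, with $K_0$ a proper subfield.

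If $Y$ projects onto every $R_i$, then two projections have the same kernel, by the Chinese remainder theorem. This gives operation 1. Otherwise maximality shows that just one factor $\mathrm M_m(K)$ is replaced, by a maximal proper semisimple subring $Y_i$.

The centre of $Y_i$ generates a commutative semisimple $K$-algebra. If this is larger than $K$, it contains a nontrivial idempotent or is an extension field, giving operation 2 or 3. Otherwise $Y_i\cong\mathrm M_a(K_0)$ with $K_0\subseteq K$, and $KY_i\cong\mathrm M_a(K)$. If $a<m$, then $Y_i$ lies properly in the centraliser of a nontrivial idempotent, contrary to maximality. So $a=m$, and conjugating matrix units gives operation 4. This proves the claim.

Now fix $n$ and the factors involved.

* In operation 1, $n=|R_i|$ and there are at most $n^2$ isomorphisms.
* In operation 2, $n=|K|^{2a(m-a)}$ determines $\{a,m-a\}$, and there are at most $4n$ idempotents of rank $a$.
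* In each of operations 3 and 4, $n\ge|R_i|^{1/2}$, and $n$ determines $Y_i$ up to conjugacy in $R_i$.

Altogether, there are at most $5d^2n^2$ choices for $Y$ of index $n$.

Each operation strictly decreases $\sum_i[K_i:\mathbb F_p](2m_i-1)$. Hence chains have length less than $2df$. Put $Q=q^{d^2}$. By (2), there are at most $3Q^4(5d^2)^{2df}$ unrefinable chains starting at $\mathrm M_d(\mathbb F_q)$, and each has at most $2^{2df}$ subchains. Since $2^f\le q$, the result follows. ∎

We now factorise the Möbius function. Fix an irreducible $G\le\Gamma$. For $H\le G$, let $R_H$ be the subring of $\mathrm{End}_{\mathbb F_p}(V)$ generated by $F$ and $H$. Put
$$E(H)=\mathrm{End}_{R_H}(V)=\{x\in\mathrm{End}_F(V):xh=hx\text{ for all }h\in H\}.$$
By Schur's lemma, $E(G)$ is a field. Let $\mathcal E$ be the poset of semisimple subrings of $\mathrm{End}_F(V)$ containing $E(G)$, and put $\lambda(E)=\mu_{\mathcal E}(E(G),E)$.

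A *flag* $\mathcal F$ is a chain of submodules $0=U_0<\dots<U_l=V$. Write $\varepsilon(\mathcal F)=(-1)^{l-1}$, and let $G_{\mathcal F}$ be its stabiliser.

**Proposition 5.3.** *For every $H\le G$,*
$$\mu(H,G)=\sum\varepsilon(\mathcal F)\,\lambda(E)\,\mu(K,G),$$
*summed over the flags $\mathcal F$, rings $E\in\mathcal E$ and irreducible subgroups $K\le G$ with $G_{\mathcal F}\cap C_G(E)\cap K=H$.*

*Proof.* Set
$$\varphi=\sum_{\mathcal F}\varepsilon(\mathcal F)e_{G_{\mathcal F}},\qquad\psi=\sum_{E\in\mathcal E}\lambda(E)e_{C_G(E)},\qquad\chi=\sum_{K\text{ irreducible}}\mu(K,G)e_K.$$
By (1), it suffices to show that $\varphi(H)\psi(H)\chi(H)=[H=G]$ for all $H\le G$.

The number $-\varphi(H)$ is the value $\mu(0,V)$ in the lattice of $R_H$-submodules of $V$. It vanishes unless $V$ is a sum of simple $R_H$-modules. So assume that $V$ is semisimple over $R_H$. Then $E(H)\in\mathcal E$, and
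$$\psi(H)=\sum_{E\in\mathcal E,\ E\subseteq E(H)}\lambda(E)=[E(H)=E(G)].$$
If $H$ is reducible, then $E(H)$ contains a nontrivial idempotent, so $\psi(H)=0$. If $H$ is irreducible, then so are its overgroups, and $\chi(H)=[H=G]$. Finally, $\varphi(G)=\psi(G)=1$. ∎

Define
$$A(n)=\#\{\mathcal F:|G:G_{\mathcal F}|\le n\},\qquad B(n)=\sum_{\substack{E\in\mathcal E\\|G:C_G(E)|\le n}}|\lambda(E)|,\qquad C(n)=\sum_{\substack{K\text{ irreducible}\\|G:K|\le n}}|\mu(K,G)|.$$
Proposition 5.3 gives
$$\sum_{|G:H|\le n}|\mu(H,G)|\le A(n)B(n)C(n).\tag{4}$$

The space $\mathbb F_q^k$ has at most $2^kq^{k^2}$ flags of subspaces, so $A(n)\le q^{O(d^2)}$. Since $\mathrm{End}_F(V)\subseteq\mathrm M_{ud}(\mathbb F_q)$, Lemma 5.2 and Hall's chain formula give the same bound for $B(n)$. Proposition 5.1 gives it for $C(n)$. We have proved the following, which contains Theorem D.

**Theorem 5.4.** *If $G\le\Gamma$ is irreducible, then $\sum_{H\le G}|\mu(H,G)|\le q^{O(d^2)}$.* ∎

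## 6. Almost simple groups

For $N\trianglelefteq G$, put
$$a_{G,N}(n)=\sum_{HN=G,\ |G:H|\le n}|\mu(H,G)|.$$

**Theorem 6.1.** *If $G$ is almost simple with socle $S$, then $a_{G,S}(n)\le n^{O(1)}$ for all $n\ge2$.*

Theorem 5.4 will handle everything except subgroups of small index in classical groups of large dimension. We describe those subgroups first.

Call $J\le\mathrm{GL}_d(q)$ *standard of codimension $k$* if there is a decomposition $\mathbb F_q^d=U\oplus W$, with $\dim U=k$, such that $J$ is trivial on $U$ and acts on $W$ as a classical subgroup over $\mathbb F_q$. In the next two lemmas, $\Omega\le\mathrm{GL}_d(q)$ is a classical subgroup over $\mathbb F_q$.

**Lemma 6.2.** *There is an absolute constant $d_0$ with the following property. If $d\ge d_0$ and $M$ is a maximal subgroup of $\Omega$ of index $n<q^{d^2/20}$, then $M$ contains a standard subgroup of codimension $k$, where $q^{kd}\le n^{10}$. Moreover, $M$ is reducible unless $q$ is even, $\Omega=\mathrm{Sp}_d(q)$ and $M=\mathrm O_d^\pm(q)$.*

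*Proof.* In the exceptional case, take $\Omega_d^\pm(q)$ with $k=0$. Assume that we are not in this case. Since $M\ge Z(\Omega)$, (R4) applies.

For large $d$, the orders listed in [13, Chapter 4] show that the remaining members of $\mathcal C_2,\dots,\mathcal C_8$ have order at most $|\Omega|^{2/3}$. The same holds for the last two alternatives in (R4). Since $|\Omega|\ge q^{d^2/3}$, all of these have index at least $q^{d^2/9}$.

So $M\in\mathcal C_1$ is the stabiliser of a subspace $T$. Put $j=\min(\dim T,d-\dim T)$. If $T$ is totally singular for a nondegenerate form, the order formulas give $n\ge q^{j(d-2j)+j(j-1)/2}$. In the other cases, $n$ is at least an absolute positive constant times $q^{j(d-j)}$. Hence $n\ge q^{jd/5}$ for large $d$, and so $j<d/4$.

In the linear case, take a decomposition $U\oplus W$ with $\dim U=j$ and $T\in\{U,W\}$, and let $J=\mathrm{SL}(W)$. In the other cases, $T$ or $T^\perp$ lies in a nondegenerate subspace $U$ of dimension at most $2j$. Let $J$ be the quasisimple isometry group of $W=U^\perp$. In both cases $J\le M$, and $q^{kd}\le q^{2jd}\le n^{10}$. ∎

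**Lemma 6.3.** *Let $d\ge2d_0$, and let $H\le\Omega$ have index at most $n<q^{d^2/80}$.*

1. *$H$ contains a standard subgroup of codimension $k$ with $q^{kd}\le n^{20}$. In particular, $k<d/4$.*
2. *If the composition factors of $H$ on $\mathbb F_q^d$ all have the same dimension, then $H'$ is quasisimple and $|H:H'|\le2$.*

*Proof.* Choose a standard subgroup $J\le\Omega$ of least order subject to
$$|J:H\cap J|\;q^{kd/20}\le n,\tag{5}$$
where $k$ is its codimension. This is possible, since $\Omega$ satisfies (5). Then $k<d/4$, so $d-k\ge d/2\ge d_0$.

Suppose that $J\not\le H$, and let $M$ be a maximal subgroup of $J$ containing $H\cap J$. Then $|J:M|<q^{(d-k)^2/20}$. By Lemma 6.2, $M$ contains a standard subgroup $J_1$ of total codimension $k+k_1$, where
$$|J:M|\ge q^{k_1(d-k)/10}\ge q^{k_1d/20}.$$
Since $|J_1:H\cap J_1|\le|M:H\cap J|$, the smaller group $J_1$ also satisfies (5). This contradiction proves part 1.

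By part 1, some composition factor of $H$ has dimension greater than $d/2$. So in part 2 the group $H$ is irreducible. By Lemma 6.2, either $H=\Omega$, or $\Omega$ is symplectic, $q$ is even and $H\le\mathrm O_d^\pm(q)$.

In the latter case, $H_1=H\cap\Omega_d^\pm(q)$ has index at most $2$ in $H$ and index at most $n$ in $\Omega_d^\pm(q)$. By Clifford's theorem, its composition factors have equal dimensions. The preceding paragraph, applied in $\Omega_d^\pm(q)$, gives $H_1=\Omega_d^\pm(q)$. ∎

**Proof of Theorem 6.1.** We may ignore finitely many groups. By (R5), we may assume that $S$ is of Lie type. We may also assume that some proper supplement to $S$ has index at most $n$, so that $S$ has a proper subgroup of index at most $n$.

In each case below, $\mathbb F_q$ has degree at most $3$ over the field of definition of $S$. The lower bounds for representation degrees in [15] therefore give
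$$q\le n^{O(1)}.\tag{6}$$

*Case 1: $S$ is exceptional, or classical of dimension less than $2d_0$.*

Write $S=O^{p'}(\mathbf G^\sigma)$, with $\mathbf G$ simple of adjoint type and $\sigma$ a Steinberg endomorphism in standard form. Take $q$ minimal such that a power of $\sigma$ is the standard $q$-Frobenius map.

Let $A_0\le\mathrm{Aut}(S)$ be generated by $\mathbf G^\sigma$, the field automorphisms and, in the untwisted simply laced types, the graph automorphisms. Then $|\mathrm{Aut}(S):A_0|\le2$ by [10, §2.5]. The group $A_0$ acts semilinearly on the $\mathbb F_q$-form of the Lie algebra of $\mathbf G$, whose dimension is bounded.

Put $G_1=G\cap A_0$. Since $S$ is not a $p$-group, it acts nontrivially on some $G_1$-composition factor $V_1$ of this space. So $G_1$ embeds irreducibly in $\Gamma\mathrm L(V_1)$. If $G\ne G_1$, use the usual embedding $G\le G_1\wr\mathrm{Sym}(2)$. Then $G_1$ is irreducible on each of $V_1$ and $V_2$, and $G$ interchanges them.

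In either case, $G$ is an irreducible subgroup of $\Gamma$ with $d=O(1)$. Theorem 5.4 and (6) give the result.

*Case 2: $S=\Omega/Z(\Omega)$, where $\Omega\le\mathrm{GL}_d(q)$ is classical over $\mathbb F_q$ and $d\ge2d_0$.*

If $G\le\mathrm{P\Gamma L}_d(q)$, let $\widetilde G$ be its full preimage in $\Gamma\mathrm L_d(q)$, and take $u=1$. Otherwise $\Omega=\mathrm{SL}_d(q)$. Let $\widetilde G$ be the full preimage of $G$ in $\Gamma\mathrm L_d(q)\rtimes\langle\iota\rangle$, where $\iota$ is the inverse transpose automorphism. Take $u=2$, let $x\in\Gamma\mathrm L_d(q)$ act as $(x,x^\iota)$, and let $\iota$ interchange $V_1$ and $V_2$.

In both cases, $\widetilde G\le\Gamma$ is irreducible, and every subgroup of $\widetilde G/\Omega$ is generated by $O(1)$ elements. Taking preimages preserves indices and Möbius values. So it suffices to bound the left side of (4) for $\widetilde G$. If $n\ge q^{d^2/80}$, Theorem 5.4 does this. Assume that $n<q^{d^2/80}$.

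*Bounding $C(n)$.* Let $K\le\widetilde G$ be irreducible of index at most $n$. The stabiliser of $V_1$ in $K$ is irreducible on $V_1$ and normalises $K\cap\Omega$. By Clifford's argument, the composition factors of $K\cap\Omega$ on $V_1$ have equal dimensions.

By Lemma 6.3(2), $Y=(K\cap\Omega)'$ is quasisimple, and every subgroup of $K/Y$ is generated by $O(1)$ elements. Lemma 3.1 gives $\tau(K)=O(1)$. Proposition 3.3, with weight bound $n$, now gives $C(n)\le n^{O(1)}$.

*Bounding $A(n)$ and $B(n)$.* By Lemma 6.3(1), each flag counted by $A(n)$ is stabilised by a standard subgroup $J\le\Omega$ of codimension $k$ with $q^{kd}\le n^{20}$. Likewise, each ring occurring in $B(n)$ is centralised by such a subgroup. The number of possible associated decompositions $V_1=U_1\oplus W_1$ is at most $\sum_kq^{2kd}\le2n^{40}$.

Fix one decomposition. If $u=2$, then $V_2$ is dual to $V_1$ as an $\Omega$-module, and we take the dual decomposition $V_2=U_2\oplus W_2$. The group $J$ is trivial on each $U_i$, and it is nontrivial and absolutely irreducible on each $W_i$. Consequently:

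* the $J$-invariant submodules are the sums of subspaces of the $U_i$ and some of the $W_i$;
* the centraliser of $J$ in $\mathrm{End}_F(V)$ is $\prod_i(\mathrm{End}(U_i)\times\mathbb F_q)$.

This lattice and this ring depend only on the decomposition. They embed in the subspace lattice of $\mathbb F_q^{u(k+1)}$ and in $\mathrm M_{u(k+1)}(\mathbb F_q)$, respectively. By the flag count and Lemma 5.2, the decomposition contributes at most $q^{O((k+1)^2)}$ to each of $A(n)$ and $B(n)$. By (6), this is at most $q^{O(kd+1)}\le n^{O(1)}$.

Thus $A(n)$, $B(n)$ and $C(n)$ are all at most $n^{O(1)}$, and (4) completes the proof. ∎

## 7. Arbitrary groups

**Proposition 7.1.** *There is an absolute constant $c_2$ such that $a_{L,N}(n)\le n^{c_2}$ whenever $n\ge2$ and $L$ has a unique minimal normal subgroup $N$, which is nonabelian.*

*Proof.* Write $N=T_1\times\dots\times T_k$ with the $T_i$ simple. Put $L_1=N_L(T_1)$, and let $\pi:L_1\to\mathrm{Aut}(T_1)$ be the conjugation map. The group $X=\pi(L_1)$ is almost simple, with socle $T=\pi(N)$.

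Let $\mathcal S=\{H\le L:HN=L\}$. For $H\in\mathcal S$, put $H_1=H\cap L_1$. Then $H$ permutes the $T_i$ transitively, and $\pi(H_1)T=X$. Call $H\in\mathcal S$ *full* if $\pi(H_1)=X$. Overgroups of full subgroups are full. Hence, for $H\in\mathcal S$,
$$[H=L]=\Bigl(\sum_{YT=X}\mu(Y,X)\,[\pi(H_1)\le Y]\Bigr)\Bigl(\sum_{K\text{ full}}\mu(K,L)\,e_K(H)\Bigr).\tag{7}$$

*Step 1: expanding the first factor.* For $YT=X$, let $\Delta_Y$ be the set of maps $\xi:L\to X/Y$ such that $\xi(ax)=\pi(a)\xi(x)$ for all $a\in L_1$ and $x\in L$. The group $L$ acts on $\Delta_Y$ by right translation of the argument. Evaluation at $k$ coset representatives identifies $\Delta_Y$ with $(X/Y)^k$ and shows that $N$ is transitive on it. So each stabiliser $L_\xi$ has index $|X:Y|^k$.

Let $H\in\mathcal S$. Since $L=L_1H$, the map $\xi\mapsto\xi(1)$ is a bijection from the $H$-fixed points of $\Delta_Y$ to the $\pi(H_1)$-fixed points of $X/Y$. Therefore
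$$[\pi(H_1)\le Y]=\sum_{\xi\in\Delta_Y,\ \xi(1)=Y}e_{L_\xi}(H).$$

Substitute this in (7). On $\mathcal S$, the functions $e_K$ with $K\in\mathcal S$ are linearly independent, and the others vanish. Comparing coefficients with (1) gives
$$a_{L,N}(n)\le n\,a_{X,T}(n)\sum_{K\text{ full},\ |L:K|\le n}|\mu(K,L)|.\tag{8}$$

*Step 2: the structure of full subgroups.* If $K$ is full, then $\pi(K\cap N)$ is normal in $X$. So $K\cap N$ is trivial or subdirect in $N$.

A subdirect subgroup $D$ of $N$ is a product of full diagonal subgroups over the parts of a partition of the factors (Scott's lemma). In particular, $D$ is self-normalising in $N$. If $D=K\cap N$, it follows that $K=N_L(D)$, and the partition is $L/N$-invariant.

Every proper full subgroup therefore has index at least $|N|^{1/2}$. By (8) and Theorem 6.1, it now suffices to show that there are $|N|^{O(1)}$ chains $L=K_0>K_1>\cdots$ of full subgroups. Only the last term of such a chain can be a complement to $N$.

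*Step 3: chains without complements.* Here $D_i=K_i\cap N\cong T^{k_i}$ determines $K_i$, and $k_{i+1}\le k_i/2$. Given $D_i$, the subgroup $D_{i+1}$ determines an $L/N$-invariant partition of the $k_i$ factors of $D_i$. By transitivity, this partition is determined by one of its parts.

So there are at most $(2|\mathrm{Aut}\,T|)^{k_i}$ choices for $D_{i+1}$. Since $|\mathrm{Aut}\,T|\le|T|^2$, there are at most $|T|^{3k_i}$ choices including that of stopping. As $\sum k_i\le2k$, there are at most $|N|^6$ such chains.

*Step 4: full complements.* A full complement $K$ defines an epimorphism $\theta:L_1/N\to X$ by $\theta(hN)=\pi(h)$ for $h\in K\cap L_1$. Its kernel is the centraliser of a nonabelian chief factor of $L_1/N$. Since $L\le\mathrm{Aut}(T)\wr\mathrm{Sym}(k)$, there are at most $\log_2|L|\le|N|$ possible kernels. Each gives at most $|\mathrm{Aut}\,X|\le|\mathrm{Aut}\,T|\le|N|^2$ epimorphisms.

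Define $\eta:L\to T$ by $\eta(vh)=\pi(v)$ for $v\in N$ and $h\in K$. The stabiliser of $\eta$ under right translation contains $K$. If $v\in N$ lies in this stabiliser, then $\pi(hvh^{-1})=\eta(hv)=\eta(h)=1$ for all $h\in K$, so $v=1$. Thus the stabiliser is $K$, and $\eta$ determines $K$.

Direct calculation gives
$$\eta(ax)=\pi(a)\,\eta(x)\,\theta(aN)^{-1}\qquad(a\in L_1,\ x\in L).$$
So $\eta$ is determined by $\theta$ and its values at $k$ coset representatives. Hence there are at most $|N|^4$ full complements. Together with Step 3, this gives the required bound on chains. ∎

**Proof of Theorem B.** Put $c=c_2+2$, and use induction on $|G|$. Let $N$ be a minimal normal subgroup of $G$. For $H\le G$,
$$[H=G]=\Bigl(\sum_{K\ge N}\mu(K,G)e_K(H)\Bigr)\Bigl(\sum_{YN=G}\mu(Y,G)e_Y(H)\Bigr).$$
Indeed, the first factor is $[HN=G]$, and the second is $[H=G]$ when $HN=G$. This is Gaschütz's factorisation [7].

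For $K$ and $Y$ as in these sums, $KY=G$, so $|G:K\cap Y|=|G:K||G:Y|$. Compare coefficients, and apply induction to $G/N$. It remains to prove
$$\sum_{YN=G,\ Y\ne G}\frac{|\mu(Y,G)|}{|G:Y|^{s+c}}\le\sum_{M\text{ maximal},\ N\not\le M}|G:M|^{-s}.\tag{9}$$

If $N$ is abelian, every proper supplement is maximal, and (9) is clear.

Suppose that $N$ is nonabelian, and put $C=C_G(N)$. Let $Y$ be a proper supplement with $\mu(Y,G)\ne0$. Then $Y$ is an intersection of maximal subgroups. If one of them, say $M$, does not contain $C$, then $M\cap N$ is normal in $MC=G$. So $M\cap N=1$ and $Y=M$. These $Y$ are accounted for by the terms on the right of (9) with $C\not\le M$.

Every other such $Y$ contains $C$. Then $Y/C$ supplements the unique minimal normal subgroup $NC/C$ of $G/C$. If there is such a $Y$, let $m$ be the least index of a proper supplement containing $C$. This index is attained by a maximal subgroup $M_0\ge C$ with $N\not\le M_0$. By Proposition 7.1, these $Y$ contribute at most
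$$\sum_{n\ge m}n^{c_2-s-c}\le m^{-s}\sum_{n\ge2}n^{-2}\le|G:M_0|^{-s}.$$
This proves (9). ∎

**Proof of Theorem C.** Let $S$ be the socle of $G$. By (R1), $G$ has at most $n^b$ maximal subgroups of index $n$ not containing $S$. By Lemmas 3.1 and 3.2 applied to $G/S$, it has at most $n^{O(1)}$ containing $S$. So the product in Theorem B is at most $2$ for a suitable absolute constant $s$. Hence $\sum_{|G:H|=n}|\mu(H,G)|\le2n^{s+c}$ for $n\ge2$, and the case $n=1$ is trivial. ∎

**Proof of Theorem A.** Since $\mu(M,G)=-1$ for maximal $M$, we have $\sigma_{\max}(G)\le\sigma_\mu(G)$.

Any finite set of open subgroups contains a common open normal subgroup $N$, and $\mu(H,G)=\mu(H/N,G/N)$ for $H\ge N$. Applying Theorem B to the finite quotients of $G$ gives
$$\sum_H\frac{|\mu(H,G)|}{|G:H|^{s+c}}\le\exp\Bigl(\sum_M|G:M|^{-s}\Bigr)\qquad(s\ge0).$$
Thus $\sigma_\mu(G)\le\sigma_{\max}(G)+c$.

If $G$ is PFG, then $\sigma_{\max}(G)<\infty$ by (R6). So $P_G(s)$ converges absolutely, and is analytic, for $\operatorname{Re}s>\sigma_\mu(G)$. The probability that $k$ random elements generate $G$ is the limit of $P_{G/N}(k)$ over the open normal subgroups $N$. For $k>\sigma_\mu(G)$, absolute convergence shows that this limit is $P_G(k)$. ∎
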